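\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof}:\, }
\newcommand{\ep}{\hfill$\Box$\medskip}

\begin{document}
\title{Spurious poles of diagonal Pad\'e approximants in every
neighbourhood of the origin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a function, meromorphic in the plane and analytic at the
origin, whose $n$th diagonal Pad\'e approximant has a pole tending to the
origin as $n\to\infty$. The Baker--Gammel--Wills conjecture therefore fails
for functions meromorphic in the plane, and it cannot be saved by shrinking
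the disc of convergence. The poles arise as spurious eigenvalues of
truncated Jacobi matrices.
\end{abstract}

\section{Introduction}
In 1961, Baker, Gammel and Wills \cite{BGW} made the following conjecture.
If $F$ is meromorphic in a disc and analytic at its centre, then a
subsequence of the diagonal Pad\'e approximants $[n/n]$ converges to $F$
uniformly on compact subsets of the disc which omit the poles of $F$. The
difficulty is that the approximants can have spurious poles, unrelated to
any singularity of $F$. For $F$ meromorphic in the whole plane, Nuttall
\cite{N} and Pommerenke \cite{P} proved convergence in measure and in
capacity. Lubinsky \cite{L1} verified the conjecture for a class of entire
functions, including those whose Taylor coefficients decay fast enough.
For each row of the Pad\'e table, Buslaev, Gonchar and Suetin \cite{BGS}
showed that a subsequence always converges in some smaller disc.

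In 2001, Lubinsky \cite{L2} disproved the conjecture, and Buslaev \cite{B}
then gave a counterexample which is algebraic and holomorphic in the disc.
In both examples the approximants do converge near the origin, and neither
function is meromorphic in the plane. This left two weaker forms of the
conjecture, which as far as we know have remained open; see
\cite{ABMS,L3} for surveys. The first asks only for a subsequence converging
uniformly in {\em some} neighbourhood of the origin. The second restricts
the conjecture to functions meromorphic in the plane. Our aim is to show
that both are false. Theorem \ref{main} gives a function meromorphic in the
plane for which $[n/n]$ has a pole $\zeta_n$ with $\zeta_n\to0$ along the
full sequence. We do not settle the case of entire functions.

We view spurious poles as spurious eigenvalues, like those in
the work of Brown, Greenberg and Marletta \cite{BGM}
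on the truncation of singular differential operators. They locate spectrum
by matching, at an interior point, the solutions which belong to the two
ends. They show that a change made at one end acts through a finite rank
term built from such solutions. They also observe that {\em every} member
of a sequence of truncations can be made to carry a spurious eigenvalue
\cite[\S 6]{BGM}. Similar features appear below for complex Jacobi matrices, whose
truncations give the Pad\'e approximants \cite{Be}. Here we may not select
the truncation points, so we must design the operator instead.

The new tool is Theorem \ref{fold}. It averages the spectra of two periodic
matrices, in a potential theoretic sense, and keeps the spurious eigenvalues
of both. Its proof borrows the folding of continued fractions \cite{PS}, a
kernel of Gelfand--Levitan type, and the cancellation of errors by
composition used in splitting methods \cite{S}. We apply it repeatedly,
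starting from a variant of Lubinsky's example, until the spectrum is
arbitrarily small compared with its distance from the spurious eigenvalues.

\section{Jacobi matrices and their truncations}
A Jacobi matrix $J$ acts on two-sided sequences by
\[ (Jy)_j=a_jy_{j+1}+b_jy_j+a_{j-1}y_{j-1},\qquad
   a_j,b_j\in\Cc,\quad a_j\ne0 . \]
Any three term recurrence with nonzero off-diagonal coefficients takes this
symmetric form when the $y_j$ are multiplied by suitable constants. We write
\[ [y,x]_j=a_j(y_{j+1}x_j-y_jx_{j+1}),\qquad \|y\|_j=|y_j|+|y_{j+1}| . \]
For two solutions of $Jy=zy$ the bracket is independent of $j$.

Suppose that $J$ has period $p$. Its {\bf discriminant} $\Delta$, the trace
of the monodromy matrix, is a polynomial of degree $p$. Its {\bf Lyapunov
exponent} $\gamma$ is $1/p$ times the logarithm of the spectral radius of
that matrix, so
\begin{equation}\label{lyap}
 \gamma=p^{-1}\log^+|\Delta|+O(1/p).
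\end{equation}
The function $\gamma$ is continuous and subharmonic. It vanishes precisely
on the spectrum, is harmonic elsewhere, and equals $\log|z|+O(1)$ at
infinity.

We call $J$ {\bf eventually periodic} if it agrees with periodic matrices,
its {\bf tails}, for large negative and for large positive $j$. Off the
spectrum of the left tail there is a solution $u$ decaying at $-\infty$.
Off the spectrum of the right tail there is a solution $s$ decaying at
$+\infty$. Each spans a line which depends analytically on $z$, and no
component $u_j$ or $s_j$ vanishes identically. A point is in the resolvent
set of $J$ exactly when both solutions exist and $[u,s]\ne0$. The zeros of
$u_j$ and $s_j$ are the eigenvalues of the two half-line problems obtained
by cutting $J$ at the site $j$.

\begin{Definition}
Let $H$ be an open set disjoint from the spectrum of $J$. We say that $J$
is {\bf left polluted} in $H$ if some compact subset of $H$ contains a zero
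of every $u_j$. It is {\bf polluted} in $H$ if the same also holds for
the $s_j$.
\end{Definition}

A {\bf family} will mean a set of eventually periodic matrices depending
continuously on a parameter in a compact metric space, with fixed periods
and a fixed non-periodic range of sites. The next lemma is a standard limit
operator argument (cf.\ \cite{RRS}).

\begin{Lemma}\label{stab}
Let $O$ and $H$ be disjoint open sets. Suppose that each member of a family
has its spectrum in $O$ and is (left) polluted in $H$. If $L$ is large
enough, the same is true of any eventually periodic matrix $\tilde J$ in
which every segment of length $L$ is within $1/L$ of a segment of a member.
\end{Lemma}
\pf By compactness, $\|(J-z)y\|\ge c\|y\|$ in $\ell^2$ for all members $J$
and all $z\notin O$. Take a partition $\sum\psi_k^2=1$ with supports of
length $L/2$ and slopes $O(1/L)$. Applying the inequality to each $\psi_ky$
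gives $\|(\tilde J-z)y\|\ge(c-O(1/L))\|y\|$. As $\tilde J$ equals its
transpose, its resolvent exists and is uniformly bounded off $O$.

Suppose that pollution fails for a sequence with $L\to\infty$. After
shifting, we may assume that $u_0$, say, has no zeros in compact sets which
exhaust $H$. A subsequence converges entrywise to a matrix $J^*$ which is a
shift of a member or of one of its tails. The resolvents converge strongly.
The line of $(u_0,u_1)$ is determined by the resolvent columns numbered 1
and 2, so these lines converge locally uniformly in $H$. Now $u_0^*$ has a
zero in $H$; for a tail, this follows by letting $j\to\pm\infty$ in the
member. This contradicts Hurwitz's theorem. \ep

\begin{Definition}
Let $A$ and $B$ be periodic, and let $r\le R$. An {\bf $(r,R)$-link} from
$A$ to $B$ is an eventually periodic matrix, with left and right tails
shifts of $A$ and $B$, which has spectrum in $|z|<r$ and is left polluted
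in $|z|>R$.
\end{Definition}

Lemma \ref{stab} has two consequences. First, $(r,R)$-links can be composed,
by joining them along a long periodic stretch. Second, let $J(\sigma)$,
$-1\le\sigma\le1$, be a periodic family with spectra in $O$, polluted in
$H$. Take $a_j,b_j$ from $J(\sigma_j)$, where $\sigma_j$ increases slowly
enough from $-1$ to $1$ and is constant for large $|j|$. The resulting
matrix has spectrum in $O$ and is polluted in $H$. We call it a {\bf slow
passage} along the family.

\section{Averaging two spectra}
\begin{Definition}
A {\bf profile} is a harmonic function $v$ on $|z|\ge1/2$, with positive
radial derivative, such that $v<0$ on $|z|=1/2$ and $v-\log|z|$ is bounded.
We put $v^+=\max(v,0)$, with $v^+=0$ for $|z|<1/2$. A periodic matrix is
{\bf $\eta$-adapted} to $v$ if $|\gamma-v^+|<\eta$ throughout $\Cc$.
\end{Definition}
The spectrum of such a matrix lies in $\{v^+<\eta\}$.

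\begin{Theorem}\label{fold}
Let $J(\sigma)$, $-1\le\sigma\le1$, be a periodic family, polluted in an
open half-plane $H$. Suppose that
\begin{description}
\item[(a)] $J(-1)$ and $J(1)$ are $\eta$-adapted to profiles $v_1$ and $v_2$;
\item[(b)] every $J(\sigma)$ has spectrum in
 $\{v_1^+<\eta\}\cup\{v_2^+<\eta\}$;
\item[(c)] $v_1^+,v_2^+\ge9\eta$ on $H$ and on $|z|\ge2$.
\end{description}
Then for every $\eta'>0$ there is a periodic matrix $\hat J$ such that
\begin{description}
\item[(1)] $\hat J$ is $\eta'$-adapted to $\frac12(v_1+v_2)-7\eta$;
\item[(2)] $\hat J$ is polluted in $H$;
\item[(3)] if $R\ge2$ and $H\subset\{|z|>R\}$, there is a $(2,R)$-link from
 $J(-1)$ to $\hat J$.
\end{description}
If the matrices and profiles depend continuously on further parameters in a
compact metric space, the matrices $\hat J$ can be chosen to form a family.
\end{Theorem}

The proof occupies the rest of this section. The matrix $\hat J$ will run
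back and forth along a long piece of a slow passage, with a small change at
each turn.

\subsection{The decaying solutions}
Replace $v_i$ by $v_i-\eta$, and put $\theta=2\eta$ and
$\bar v=\frac12(v_1+v_2)$. The profile required in (1) is now
$\bar v-3\theta$. Let
\[ D_i=\{v_i^+=0\},\qquad \Omega_i=\{v_i\ge0\},\qquad
   G=\{v_1\ge4\theta,\ v_2\ge4\theta\}. \]
The $D_i$ are star-shaped with analytic boundaries, and $G$ contains $H$ and
$\{|z|\ge2\}$. Let $\Phi_i$ be analytic on $|z|\ge1/2$, with
$|\Phi_i|=e^{v_i}$ and $\Phi_i'(\infty)>0$.

Fix a slow passage $J^0$ along $J(\sigma)$; by compactness one speed serves
for all values of the parameters. Its spectrum lies in
$\operatorname{int}D_1\cup\operatorname{int}D_2$. Its tails have spectra in
$\operatorname{int}D_1$ and $\operatorname{int}D_2$. Their exponents satisfy
$\gamma_i\le\theta$ on $D_i$, and $\gamma_i\ge v_i$ on $\Omega_i$ by the
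minimum principle.

Let $n$ be large. We denote by $\cal B$ the polydisc of matrices obtained
from $J^0$ by changing $b_j$ $(|j|\le n)$ and $a_j$ $(-n\le j<n)$ by less
than $n^{-2}$. All estimates below are uniform in $\cal B$, in the
parameters, and for bounded $z$.

The spectral projection $\Pi(z)$ of the monodromy of the $i$th tail is
analytic on a simply connected neighbourhood of $\Omega_i\cup\{\infty\}$.
The solution of $Z'=(\Pi'\Pi-\Pi\Pi')Z$, $Z(\infty)=I$, supplies an analytic
basis of eigenvectors there \cite[II, \S4.2]{K}, continuous in the
parameters. We use these bases to fix $u$ on $\Omega_1$ and $s$ on
$\Omega_2$, and multiply by powers of $z$ so that $u_j$ and $s_j$ have exact
orders $z^j$ and $z^{-j}$ at infinity. For $J\in\cal B$ we keep the same
$u_j$ for $j\le-n$ and the same $s_j$ for $j\ge n$.

The transfer matrices of $J^0$ between sites $i,j\ge0$ are
$O(e^{|i-j|\gamma_2})$ near $\Omega_2$ and $O(e^{2\theta|i-j|})$ on $D_2$.
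The changes in the entries have sum $O(1/n)$. Gronwall's inequality
therefore gives, for $j\ge0$ and any solution $y$,
\begin{equation}\label{growth}
\begin{array}{ll}
 \|s\|_j\asymp e^{-j\gamma_2},\quad \|y\|_j\le Ce^{j\gamma_2}\|y\|_0
   &\mbox{on }\Omega_2,\\[1mm]
 \|y\|_j\le Ce^{2\theta j}\|y\|_0&\mbox{on }D_2 .
\end{array}
\end{equation}
It also shows that $s_0,s_1$ differ by $O(1/n)$ from their values for $J^0$.
The corresponding statements hold for $u$ and $j\le0$. The second
eigenvector provides, for each $J\in\cal B$, a solution $t$ analytic on
$\Omega_2$ with $[t,s]=1$ and $\|t\|_0=O(1)$.

Next we factorise $W=[u,s]$. On a fixed neighbourhood of
$(\Omega_1\cap\Omega_2)\cup\{\infty\}$ we can write $W=cze^h$, with $h$
analytic and $h(\infty)=0$. Let $\chi_i$ be a smooth cutoff function of
$v_i$, equal to 1 near $\Omega_i$ and supported in a slightly larger set.
Then $h\chi_1\chi_2$ is the sum of the Cauchy transforms of
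$h\chi_2\bar\partial\chi_1$ and $h\chi_1\bar\partial\chi_2$. These are
analytic on $\Omega_1$ and $\Omega_2$ respectively. Hence
\[ W=zW_1W_2, \]
where $W_i$ is analytic and nonzero on $\Omega_i\cup\{\infty\}$. It is
holomorphic in $J$, continuous in the parameters, and equal to $1+o(1)$
times its value for $J^0$.

\subsection{A single fold}
Let $J,J'\in\cal B$. Primes will mark the objects belonging to $J'$. For
$\eps\in\Cc$ we put
\[ X=\frac{\eps\,\Phi_1^{2n-2}}{W_1W_1'},\qquad
   Y=\eps z^2\Phi_1^{2n-2}W_2W_2',\qquad
   K_{ij}=\frac1{2\pi i}\oint Xu_iu_j'\,d\zeta , \]
with integrals taken over a large circle. Thus $X$ is analytic on
$\Omega_1$, $Y$ is analytic on $\Omega_2$, and $Y=XWW'$ on their
intersection.

\begin{Lemma}\label{kernel}
If $|i-j|\le1$ and $i,j\le n+1$, then $K_{ij}=O(|\eps|e^{4\theta n})$. If
$i,j\in\{n,n+1\}$, then on compact subsets of $\Cc\setminus D_2$
\[ \frac1{2\pi i}\oint\frac{Xu_iu_j'}{\zeta-z}\,d\zeta
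   =(Yt_it_j')(z)+O\big(|\eps|e^{4\theta n}+|Y(z)|\big). \]
\end{Lemma}
\pf Move the contour to $\partial D_1$, where $X=O(\eps)$. This deals with
$i,j\le0$. For $i,j\ge0$ let $f=Xu_iu_j'$ and $g=Yt_it_j'$. On
$\Omega_1\cap\Omega_2$ we have $u=Wt+[t,u]s$, and $\|t\|_j\|s\|_j=O(1)$ by
(\ref{growth}). Hence $f-g=O(X)$ there. By Cauchy's theorem in
$D_1\setminus D_2$, with suitable orientations,
\[ \int_{\partial D_1}f=\int_{\partial D_1\cap D_2}f
   +\int_{\partial D_1\setminus D_2}(f-g)+\int_{\partial D_2\cap D_1}g . \]
The first and third paths lie in $D_1\cap D_2$. There $|\Phi_1|\le1$ and the
second line of (\ref{growth}) applies. So all three integrands are
$O(|\eps|e^{4\theta n})$.

When the factor $(\zeta-z)^{-1}$ is present we also collect a residue. It is
$g(z)$ if $z\in D_1$, and $f(z)=g(z)+O(Y(z))$ otherwise. If $z$ is close to
the second path, we first push that path outwards near $z$, keeping it in
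$\{v_1\le\theta\}$. This does not affect the bound. \ep

If $Jy=zy$, let $My$ be the solution for $J'$ which agrees with $y$ at all
sites $j\le-n$. We call $M$ a {\bf left fold}. It preserves the bracket, and
$Mu=u'$.

\begin{Lemma}\label{one}
Let $n$ be large, let $|\eps|<e^{-5\theta n}$, and let $J$ lie in the
polydisc of half the radius of $\cal B$. There is a matrix
$J'={\cal L}_\eps(J)=J+O(|\eps|e^{4\theta n})$ in $\cal B$, holomorphic in
$(J,\eps)$ and continuous in the parameters, with the following properties.
For all solutions $y$ and $y'$, on compact subsets of $\Cc\setminus D_1$,
\begin{equation}\label{F1}
 [My,y']=-X[u,y][u',y']+O(\|y\|_0\|y'\|_0).
\end{equation}
On compact subsets of $\Cc\setminus D_2$,
\begin{equation}\label{F2}
 [Ms,s']=-Y+O\big((|\eps|e^{4\theta n}+|Y|)e^{-2nv_2}\big).
\end{equation}
\end{Lemma}
\pf Let $\kappa_j$ be the root near 1 of $\kappa_j^{-1}-\kappa_j=K_{jj}$.
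The orders at infinity show that $K_{ij}=0$ for $i+j\le-2n$, so $\kappa_j=1$
for $j\le-n$. We determine $J'$ from the equations
\begin{equation}\label{GL}
 a'_{j-1}=\frac{\kappa_{j-1}}{\kappa_j}\,a_{j-1},\qquad
 b_j'=b_j+\frac{a_j'K_{j,j+1}-a_{j-1}K_{j-1,j}}{\kappa_j}\qquad(|j|\le n).
\end{equation}
The right hand sides are holomorphic in $J'\in\cal B$. By Lemma
\ref{kernel} they differ from the entries of $J$ by
$O(|\eps|e^{4\theta n})=O(e^{-\theta n})$. Cauchy's estimates show that they
define a contraction near $J$, and we take its fixed point.

For solutions $y,y'$ at the point $z$, define
\begin{align*}
 \Lambda_j&=\kappa_ja_jy_{j+1}y_j'-\kappa_j^{-1}a_j'y_jy_{j+1}',\\
 I_j&=\frac1{2\pi i}\oint X(\zeta)\,[u(\zeta),y]_j\,[u'(\zeta),y']_j\,
       \frac{d\zeta}{\zeta-z}.
\end{align*}
Since $[u(\zeta),y]_j-[u(\zeta),y]_{j-1}=(\zeta-z)u_jy_j$, we find
\[ I_j-I_{j-1}=(a_j'K_{j,j+1}-a_{j-1}K_{j-1,j})y_jy_j'
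     +K_{jj}(a_{j-1}y_{j-1}y_j'-a_j'y_jy_{j+1}'). \]
The recurrences for $y,y'$ and the first equation in (\ref{GL}) give
\[ \Lambda_j-\Lambda_{j-1}=\kappa_j(b_j'-b_j)y_jy_j'
     +K_{jj}(a_{j-1}y_{j-1}y_j'-a_j'y_jy_{j+1}'). \]
These are equal by the second equation in (\ref{GL}). Also $I_{-n-1}=0$,
because its integrand is $O(\zeta^{-3})$, and $\Lambda_{-n-1}=[My,y']$.
Therefore
\[ [My,y']=\Lambda_j-I_j\qquad(|j|\le n). \]
Taking $j=0$ and moving the contour to $\partial D_1$ gives (\ref{F1}). For
(\ref{F2}) take $j=n$. As $s$ and $s'$ agree at the sites $n$ and $n+1$, we
have $\Lambda_n=-K_{nn}a_ns_ns_{n+1}$. Lemma \ref{kernel} shows that
$I_n=Y[t,s][t',s']=Y$ up to the stated error, since
$\|s\|_n=O(e^{-nv_2})$. \ep

Reflecting $j\mapsto-j$ and exchanging the indices 1 and 2, we obtain
{\bf right folds} and maps ${\cal R}_\eps$ with the corresponding properties.

\subsection{Closing the sequence of folds}
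Put ${\cal H}^1_\eps={\cal L}_\eps\circ{\cal R}_\eps$, and
${\cal H}^{k+1}_\eps={\cal H}^k_{\omega\eps}\circ{\cal H}^k_\eps$ with
$\omega=e^{i\pi/k}$. The terms in $\eps^k$ cancel in this composition, so by
induction ${\cal H}^k_\eps$ is the identity up to $O(\eps^k)$. For fixed $k$
and large $n$, the matrix ${\cal H}^k_\eps(J^0)$ is defined and lies in
$\cal B$ when $|\eps|<e^{-5\theta n}$. From now on we take
\[ |\eps|=e^{-6\theta n}. \]
By Schwarz's lemma, ${\cal H}^k_\eps(J^0)$ is within $e^{-k\theta n}$ of
$J^0$.

We thus have matrices $J^0,J^1,\ldots,J^{2N}$, where $N=2^{k-1}$, joined
alternately by right and left folds. We replace $J^{2N}$ by $J^0$. On a
fixed large disc this changes the terms of (\ref{F1}) and (\ref{F2}) by
$O(e^{(C-k\theta)n})$, with $C$ independent of $k$. We fix $k$ so large that
both formulae remain true there.

On $G$ a left fold satisfies
\begin{equation}\label{tau}
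 Mu=u',\qquad Ms=\frac{W}{W'}\,s'+\tau u',\qquad
 \tau=\frac{[Ms,s']}{W'}=-XW\,(1+o(1)).
\end{equation}
The last estimate holds on $\partial G$ by (\ref{F1}). With
$d=b'_{-n}-b_{-n}$, the recurrence at the site $-n$ gives
$[Ms,s']=-d\,s_{-n}s'_{-n}+O(z^{2n-1})$ as $z\to\infty$. Hence $\tau/(XW)$
is analytic at infinity, and the maximum principle extends the estimate to
all of $G$. In particular $d\ne0$.

Now list the sites $|j|<n$ of $J^0$ in increasing order, then those of $J^1$
in decreasing order, and so on periodically. We call each such list a
{\bf pass}, and carry solutions from pass to pass by the folds. At a left
fold, with $y'=My$, the omitted value is
\[ y_{-n}=y'_{-n}=(a_{-n}y_{-n+1}-a'_{-n}y'_{-n+1})/d . \]
Substitute this in the two equations at the site $-n+1$, and do likewise at
the right folds. The listed values then satisfy a three term recurrence
with nonzero off-diagonal coefficients. Its symmetric form is our matrix
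$\hat J$. It has period $2N(2n-1)$ and is continuous in the parameters. Up
to sign, its discriminant is the trace $\Delta$ of the product of the $2N$
folds.

\subsection{The spectrum of the folded matrix}
Fix $\ell>3\theta$, and put $m=|\eps|e^{2n\ell}$, so that $m\to\infty$.
Consider a point of the curve $\{\bar v=\ell\}$ at which
$v_1\le\ell\le v_2$, and use the basis $(s,t)$ on each pass.

For fixed data at the sites 0 and 1, $[My,y']$ is a polynomial in $z$. By
(\ref{F1}) it is $O(m)$ on the curve $\{v_1=\ell\}$, and hence also inside
that curve. A right fold sends $s$ to $s'$. So a left fold followed by a
right fold has the matrix
\[ \begin{pmatrix}1&\beta\\0&1\end{pmatrix}
   \begin{pmatrix}O(m)&O(m)\\ \nu&O(m)\end{pmatrix}
  =\begin{pmatrix}\beta\nu+O(m)&O(\beta m)\\ \nu&O(m)\end{pmatrix}. \]
Let $\eps_1,\eps_2$ be the values of $\eps$ at these two folds. Formula
(\ref{F2}) and the reflected form of (\ref{F1}) give
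\[ \nu=-\eps_1z^2\Phi_1^{2n-2}W_2^2\,(1+o(1)),\qquad
   \beta=-\eps_2\Phi_2^{2n-2}W_2^{-2}\,(1+o(1)). \]
Thus $|\beta\nu|\asymp m^2$. A single diagonal conjugation makes the
off-diagonal entries of all $N$ such matrices $O(m^{3/2})$. It follows that
\begin{equation}\label{trace}
 \Delta=c_n\,z^{2N}(\Phi_1\Phi_2)^{N(2n-2)}\,(1+o(1)),
\end{equation}
where $c_n$ is the product of the $2N$ values of $\eps$. By symmetry the
same formula holds at the points of the curve where $v_2\le v_1$.

Both $\Delta$ and the main term in (\ref{trace}) have poles of order
$2N(2n-1)$ at infinity. By the maximum principle, (\ref{trace}) holds
uniformly on $\{\bar v\ge\ell\}$. There (\ref{lyap}) shows that the exponent
of $\hat J$ is $\bar v-3\theta+o(1)$. Inside the curve it lies between 0 and
$\ell-3\theta+o(1)$, being subharmonic. Taking $\ell$ close to $3\theta$
proves (1).

\subsection{The truncations of the folded matrix}
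Let $z\in G$. By (\ref{tau}), a left fold sends the line of $s+\xi u$, with
$|\xi|\le1$, to the line of $u'+\xi's'$, with $\xi'=(1+o(1))/\tau$. Right
folds act similarly, and these maps of $\xi$ are contractions. Their
periodic fixed point gives the solution of $\hat J$ which decays at
$-\infty$. Reversing the order of the passes gives the solution which decays
at $+\infty$. On any pass, each of these is proportional to
\begin{equation}\label{pass}
 y=u+\xi s,\qquad\mbox{where}\quad n^{-1}\log|\xi|\to6\theta-2v_1,
\end{equation}
or to the reflection of such an expression. Here $\xi$ is analytic and
nonzero.

We claim that for large $n$ every $y_j$ with $|j|<n$ has a zero in $H$.
Suppose not, and pass to a subsequence along which the parameters converge,
$j/n\to\lambda$, and the matrices shifted by $j$ converge to $J^*$. As in
Lemma \ref{stab}, the lines of $u$ and $s$ at the site $j$ converge to those
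of $u^*$ and $s^*$ at the site 0. Both $u_0^*$ and $s_0^*$ have zeros in
$H$. By (\ref{growth}) and the fact that $|W|\asymp1$,
\[ \frac1n\log\frac{\|\xi s\|_j}{\|u\|_j}\ \longrightarrow\
   h=6\theta-2v_1-2\lambda\gamma_i , \]
where $i=1$ if $\lambda<0$ and $i=2$ otherwise. The harmonic function $h$ is
not identically zero. Indeed it is unbounded if $\lambda>-1$, and it is at
least $6\theta$ if $\lambda=-1$.

If $h$ has no zero in $H$, one term of (\ref{pass}) dominates. The line of
$(y_j,y_{j+1})$ then converges to that of $u^*$ or of $s^*$, and Hurwitz's
theorem gives a zero of $y_j$. Otherwise choose a small disc in $H$, centred
at a zero of $h$, on which $u_0^*s_0^*\ne0$. On this disc
$n^{-1}\log(\xi s_j/u_j)$, less an imaginary constant, converges to a
nonconstant analytic function with real part $h$. So the values of
$\log(\xi s_j/u_j)$ cover a disc of radius $cn$ centred on the imaginary
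axis. Hence $\xi s_j/u_j$ takes the value $-1$, and again $y_j$ has a zero.
This proves the claim, and with it (2).

For (3), use all the sites $j<n$ of $J^0$ as a first pass, and continue as in
$\hat J$. The solution decaying at $-\infty$ is $u$ on the first pass, and
has the form (\ref{pass}) or its reflection on later passes. For $z\in G$ it
is attracted to the growing solution of $\hat J$, so there is no spectrum in
$G$. The claim, together with the pollution of $J^0$ and $\hat J$, shows
that this matrix is left polluted in $H$. Theorem \ref{fold} is proved. \ep

\section{A first polluted matrix}
Let $\rho_0=1.005$ and, for a small $\delta>0$, let
\[ P(z)=z^{14}(z^2-\delta),\qquad U=\tfrac1{16}\log|P| . \]
Since $(3/2)^{1/16}\cos(\pi/16)>\rho_0$, the following hold when $\delta$ is
small enough.
\begin{description}
\item[(P1)] $U$ is a profile, $U>0$ for $|z|\ge\rho_0$, and
 $\big||z|\,\partial U/\partial|z|-1\big|\le1/100$ for $|z|\ge1/4$.
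\item[(P2)] If $3/2\le|\zeta|\le2$, every half-plane
 $\Re(e^{i\phi}z)>\rho_0$ contains a root of $P(z)=\zeta$.
\end{description}
We shall reduce $\delta$ once more in Lemma \ref{good}.

\begin{Definition}
A {\bf $(\rho,\eta)$-loop} is a periodic family $J_\phi$,
$\phi\in\mathbb R/2\pi\mathbb Z$, such that $J_\phi$ is $\eta$-adapted to
$U(e^{-i\phi}z)$ and polluted in $\Re z>\rho$.
\end{Definition}

\begin{Lemma}\label{base}
There is a $(\rho_0,\eta)$-loop for every $\eta>0$.
\end{Lemma}
\pf We begin with a matrix $A$ of Rogers--Ramanujan type (cf.\ \cite{L2}).
Let $b_j=0$ and $a_j=q^j$, where $q=e^{2\pi i/N}$ and $N$ is large and odd.
A shift takes $A$ to $qA$. So the discriminant, which is monic and odd, is
invariant under $z\mapsto qz$. It is therefore $z^N$.

Let $A_0$ be the restriction of $A$ to the sites $1,\ldots,N-1$, and let
$k=\lceil N^{1/3}\rceil$. By the same symmetry,
$\sum_{j=0}^{N-1}(A^{2k})_{jj}=0$. Expand this as a sum over closed walks.
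The walks which avoid the multiples of $N$ contribute
$\operatorname{tr}A_0^{2k}$. There are at least $\binom{2k}{k}$ others, and
each has weight $1+O(k^2/N)$. Hence
$|\operatorname{tr}A_0^{2k}|\ge\frac12\binom{2k}{k}$, and $A_0$ has an
eigenvalue $\zeta$ with $3/2\le|\zeta|\le2$. The corresponding solution
vanishes at 0 and $N$, so it is a Floquet solution, namely $u$ or $s$.
Reflection combined with complex conjugation takes $A$ to $qA$ and
interchanges $u$ and $s$. So every $u_j$ and every $s_j$ has a zero of
modulus $|\zeta|$.

Next we substitute $P(z)$ for $z$ and restore the Jacobi form. With $y=y_j$
and $x=a_{j-1}y_{j-1}$, one step of the substituted recurrence is
$(y,x)\mapsto((Py-x)/a_j,\,a_jy)$. Let $C$ be a polynomial of degree 15,
close to the constant 1. For generic $C$ the Hankel determinants of $C/P$ of
orders $1,\ldots,16$ are nonzero; none vanishes identically, as one sees by
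taking $P/C$ to be a factor of $P$. The continued fraction of $C/P$ then has
convergents $q_l/p_l$, $0\le l\le16$, with $p_l$ monic of degree $l$. The
pair $(p_{15},q_{15})$ is a constant multiple of the pair $(B,D)$ determined
by $BC-PD=1$ and $\deg B<16$. We replace the step above by
\[ (y,x)\mapsto\big((Py-Cx)/a_j,\ a_j(By-Dx)\big), \]
and record at each step the values $p_ly-q_lx$, $0\le l<16$. These satisfy a
three term recurrence of period $16N$, with monodromy of determinant 1. Let
$\hat A$ be its symmetric form.

As $C\to1$ we have $B\to1$ and $D\to0$, so the monodromy converges and its
trace tends to $P^N$. By (\ref{lyap}), $\hat A$ is $\eta$-adapted to $U$ if
$N$ is large and $C$ is close enough to 1. Moreover $q_l$ is the polynomial
part of $p_l(C-1)/P$, so $q_l=o(\|p_l\|)$ in any norm on polynomials. For a
decaying solution, every limit of $(p_ly-q_lx)/\|p_l\|$ is therefore a
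nonzero polynomial times $u_j\circ P$ or $s_j\circ P$. By Hurwitz's theorem
and (P2), we may take $J_\phi=e^{i\phi}\hat A$. \ep

\section{Moving the spurious eigenvalues away}
We shall average copies of a loop which have been slightly rotated and
dilated about a point on the edge of the half-plane. The main difficulty is
hypothesis (b) of Theorem \ref{fold}: a moving spectrum must stay inside the
union of its initial and final positions. A moving disc does not. We use a
non-circular profile because it can be spun slightly on the way.

For $\rho_0\le|p|\le\infty$, define on the curve $\Gamma=\{U=0\}$
\[ q(x)=\Big(1-\frac xp\Big)\frac{P'(x)}{16P(x)},\qquad
   r(x)=\Im\frac{xP'(x)}{16P(x)} . \]
For finite $p$, call a unimodular number $\omega$ {\bf good} if there are
$\zeta\in\Cc$ and $\tau\in\mathbb R$ such that $\Re(\zeta pq)+\tau r>0$ at
every zero of $\Re(\omega pq)$ on $\Gamma$.

\begin{Lemma}\label{good}
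If $\delta$ is small enough, then for every finite $p$ with $|p|\ge\rho_0$
all but finitely many $\omega$ are good.
\end{Lemma}
\pf When $\delta=0$ we have $q=1/x-1/p$. Its argument makes one turn on the
unit circle, with nonzero derivative. This persists for small $\delta$,
uniformly in $p$. Thus $\Re(\omega pq)$ has exactly two zeros $x$ and $x^*$,
which are related by $q(x^*)/q(x)<0$. It follows that $\omega$ is good
whenever
\[ g(x)=|q(x)|\,\big(|q(x^*)|\,r(x)+|q(x)|\,r(x^*)\big)\ne0 . \]
Since $g$ is real analytic, we need only show that it is not identically
zero. As $\delta\to0$, the function $-8g/\delta$ tends uniformly to
\[ (1-|p|^{-2})\Im x^2+\Big(\frac1x-\frac1p\Big)\Big(x-\frac1{\bar p}\Big)
   \Im (x^*)^2,\qquad x^*=\frac{1/\bar p-x}{1-x/p},\quad |x|=1. \]
For finite $p$ this extends to a rational function of $x$ with a pole at
$x=p$. For $p=\infty$ it equals $2\Im x^2$. So it never vanishes
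identically, and compactness in $p$ completes the proof. \ep

\begin{Theorem}\label{step}
Let $\rho\ge\rho_0$, and let $w>0$ be sufficiently small, locally uniformly
in $\rho$. Suppose that $J_\phi$ is a $(\rho,w^3)$-loop. Then for every
$\eta'>0$ there is a $(\rho e^{w^2/4},\eta')$-loop $\tilde J_\phi$. If
$\rho\ge4$, there is also a $(2,\rho/2)$-link from $J_0$ to $\tilde J_0$.
\end{Theorem}
\pf Put $\rho'=\rho e^{w^2/2}$ and $p=\rho'e^{-i\phi}$. By Lemma \ref{good},
each $\phi$ admits a pair of good directions $\omega,i\omega$. Goodness is
an open condition. A partition of unity in $\phi$ therefore gives
directions $\omega_1,\ldots,\omega_m$ and continuous functions
$\chi_k(\phi)\ge0$ with
\[ \sum\chi_k^2=2,\qquad\sum\chi_k^2\omega_k^2=0, \]
such that $\omega_k$ is good on the support of $\chi_k$, with fixed
constants $\zeta_k,\tau_k$. The same choices serve for all small $w$ and all
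nearby $\rho$.

Let $w_k=\chi_kw$. For $|\sigma_k|\le w_k$ define
\begin{align*}
 \zeta&=\sum_k\big(\omega_k\sigma_k+\zeta_k(w_k^2-\sigma_k^2)\big),&
 t&=\frac{2w^2-|\zeta|^2}4+i\sum_k\tau_k(w_k^2-\sigma_k^2),\\
 c&=\rho'(1-e^\zeta),&\alpha&=\exp(i\phi+\zeta+\zeta^2/4+t).
\end{align*}
Writing $\sigma_k$ as $w_k$ times a variable in $[-1,1]$, we obtain a family
of matrices $c+|\alpha|J_{\arg\alpha}$. They are $w^3$-adapted to the
profiles $V=U((z-c)/\alpha)$. They are all polluted in $H=\{\Re z>\rho'\}$,
because
\[ \Re c+|\alpha|\rho
   =\rho'+\rho'e^{\Re\zeta}\big(e^{-(\Im\zeta)^2/2}-\cos\Im\zeta\big)
   \ge\rho' . \]

Write $z=e^{i\phi}x$. For $x$ near $\Gamma$, differentiation gives
\[ \frac{\partial V}{\partial\sigma_k}=\Re(\omega_kpq)+O(w),\qquad
   \frac{\partial^2V}{\partial\sigma_k^2}
   \le C-2\big(\Re(\zeta_kpq)+\tau_kr\big)+O(w), \]
where $C$ does not depend on the $\zeta_k$ and $\tau_k$. We multiply these
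constants by a large number and then take $w$ small. If $w_k>0$, then at each
$x$ in a fixed neighbourhood of $\Gamma$ one of two things happens. Either
the first derivative has constant sign on the whole box $|\sigma_l|\le w_l$,
or the second derivative is negative on the whole box.

Let $V_k$ be the mean of $V$ over $\sigma_1=\pm w_1,\ldots,\sigma_k=\pm w_k$,
with $V_0=V$. The alternative just described is preserved by taking means.
So near $\Gamma$ the minimum of $V_{k-1}$ over $\sigma_k$ is attained at an
endpoint. Away from $\Gamma$, $V_{k-1}$ has the sign of $U$ and is bounded
away from zero. Hence, for small $\eta>0$,
\begin{equation}\label{union}
 \{V_{k-1}^+<\eta\}\subset
 \{V_{k-1}^+|_{\sigma_k=-w_k}<\eta\}\cup\{V_{k-1}^+|_{\sigma_k=w_k}<\eta\}.
\end{equation}

We now apply Theorem \ref{fold} to $\sigma_1,\ldots,\sigma_m$ in turn,
treating $\phi$ and the remaining variables as parameters. At the $k$th
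application we take both tolerances to be $8^{k-1}w^3$. Hypothesis (b)
follows from (\ref{union}), and (c) from (P1). The result is polluted in $H$
and $8^kw^3$-adapted to $V_k$, which supplies (a) for the next application.

At the corners of the box, $\zeta=\sum\pm w_k\omega_k$ and
$t=(2w^2-|\zeta|^2)/4$. Both $\zeta^2$ and $t$ have mean zero. Reversing all
the signs changes $\zeta$ to $-\zeta$ and fixes $t$. Since $V$ is the real
part of a holomorphic function of $(\zeta,t)$, Taylor's theorem gives
\[ V_m=U(x)+O(w^4),\qquad |x|\ge1/2 . \]

Finally let $\eta=2\cdot8^mw^3$ and $\lambda=e^{7\eta}$. By (P1), the profile
$v=U(x/\lambda)+7\eta$ differs from $U(x)$ by at most $7\eta/100$. So our
matrices are $\eta$-adapted to $v$. We apply Theorem \ref{fold} once more,
to a constant path with $v_1=v_2=v$. This gives matrices polluted in $H$ and
adapted to $U(x/\lambda)$ as closely as we please. Dividing them by
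$\lambda$ gives $\tilde J_\phi$, since $\rho'/\lambda\ge\rho e^{w^2/4}$ for
small $w$.

For the link, take $\phi=0$. Begin with a slow passage from $J_0$ to the
matrix at the corner $\sigma_k=-w_k$. Follow it by the $m+1$ links of
Theorem \ref{fold}, and end with a slow passage which performs the division
by $\lambda$. The two passages involve only members of a family moved by
affine maps close to the identity. All the pieces are therefore
$(2,\rho/2)$-links, and they can be composed. \ep

\section{The counterexample}
\begin{Theorem}\label{main}
There is a function $F$, meromorphic in $\Cc$ and analytic at $0$, such that
for all large $n$ the Pad\'e approximant $[n/n]$ of $F$ has a pole
$\zeta_n$, and $\zeta_n\to0$. In particular, no subsequence of the diagonal
approximants converges uniformly in any neighbourhood of $0$.
\end{Theorem}
\pf The restriction on $w$ in Theorem \ref{step} is locally uniform. So we
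can choose admissible $w_l$ such that $\rho_{l+1}=\rho_le^{w_l^2/4}$ tends to
infinity. Lemma \ref{base} and Theorem \ref{step} give $(\rho_l,w_l^3)$-loops
$J^{(l)}_\phi$. We discard finitely many and renumber, so that $\rho_1\ge4$.
Put
\[ A_l=\rho_l^{-1/2}J_0^{(l)},\qquad r_l=2\rho_l^{-1/2},\qquad
   R_l=\tfrac12\rho_l^{1/2}. \]
Scaling the link of Theorem \ref{step}, and following it by a slow
contraction, we obtain an $(r_l,R_l)$-link $L_l$ from $A_l$ to $A_{l+1}$.

We construct eventually periodic matrices $B_l$ whose right tails are shifts
of $A_l$. Let $B_1=A_1$. Given $B_l$, keep its entries up to a distant site
$N_l$ and continue with a matching shift of $L_l$, whose non-periodic part
begins just after $N_l$. This is $B_{l+1}$. Let $f_l=s_1/s_0$ be formed from
the decaying solution of $B_l$. It is meromorphic on $|z|\ge r_l$ and
vanishes at infinity.

For $|z|\ge r_l$, including infinity, the lines of $u$ and $s$ for $L_l$ are
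distinct. The line of $s$, carried backwards through the periodic stretch,
therefore converges uniformly to that of the decaying solution of $A_l$. We
take $N_l$ so large that $f_{l+1}$ and $f_l$ are within chordal distance
$2^{-l-2}$ on $|z|\ge r_l$. Then $f=\lim f_l$ is meromorphic for
$0<|z|\le\infty$. There is also an $R_*$ such that no $f_l$ has a pole in
$|z|\ge R_*$.

Let $y$ be the solution with $y_0=0$ and $y_1=1$, and suppose that
$R_l>R_*$. Choose a compact set $K\subset\{|z|>R_l\}$ whose interior contains
a compact set carrying a zero of every $u_j$ of $L_l$. On $K$ the function
$f_l$ is finite, so $y$ is not the decaying solution of $B_l$. Hence its
line at the site $N_l$ tends to that of the solution $u$ of $L_l$, uniformly
on $K$, as $N_l\to\infty$. Since $L_l$ is eventually periodic and has no
spectrum in $K$, the two lines then stay uniformly close at all later sites.
Hurwitz's theorem applies as in Lemma \ref{stab}. If $N_l$ is large enough,
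every $y_j$ for $B_{l+1}$ with $j\ge N_l$ has a zero in $|z|>R_l$.

Take the $N_l$ to be increasing, and let $B$ be the entrywise limit of the
$B_l$. For $B$, the polynomial $y_j$ has a zero in $|z|>R_l$ whenever
$N_l\le j\le N_{l+1}$ and $l$ is large. The expansion of $f$ at infinity is
the limit of those of the $f_l$, so it is the expansion of the continued
fraction
\[ \cfrac{a_0}{z-b_1-\cfrac{a_1^2}{z-b_2-\cdots}} \]
formed from the entries of $B$. Since no $a_j$ vanishes, the $n$th convergent
has denominator $y_{n+1}$ in lowest terms, and it differs from $f$ by
$O(z^{-2n-1})$. It is therefore the approximant $[n/n]$ of
$F(\zeta)=f(1/\zeta)$. The reciprocals of the zeros just found are the
required poles. \ep

There is no universal radius of convergence even for algebraic functions.

\begin{Corollary}
For every $\varepsilon>0$ there is a quadratic algebraic function,
holomorphic in the unit disc, such that $[n/n]$ has a pole in
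$|\zeta|<\varepsilon$ for all large $n$.
\end{Corollary}
\pf Take $f_{l+1}(R_*/\zeta)$, with $l$ so large that
$R_l>R_*\max(1,1/\varepsilon)$. Its continued fraction is eventually
periodic, so it is quadratic over the rational functions. \ep

\end{document}
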